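\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\def\reals{{\mathbb R}}
\def\integers{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\bX{{\bf X}}
\def\hx{\widehat{x}}
\def\hs{\widehat{s}}
\def\ha{\widehat{\alpha}}
\def\te{\widetilde{e}}
\def\eps{\epsilon}
\def\mmse{{\sf mmse}}
\def\risk{{\sf risk}}
\def\MSE{{\sf MSE}}
\def\Info{{\sf I}}
\def\Rows{{\sf R}}
\def\Cols{{\sf C}}
\def\normal{{\sf N}}
\def\cA{{\cal A}}
\def\cF{{\cal F}}
\def\cD{{\cal D}}
\def\cI{{\cal I}}
\def\ld{\underline{d}}
\def\ud{\overline{d}}
\def\uD{\overline{D}}
\def\de{{\rm d}}
\def\dist{{\rm dist}}
\def\spn{{\rm span}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Universal Compressed Sensing at the Information Dimension\\
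via Spatial Coupling and Subspace Message Passing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Donoho, Javanmard and Montanari proved that spatially coupled measurements can be decoded efficiently at any rate above the upper information dimension of the signal. Their decoder must know the signal distribution, and their guarantee is asymptotic and not uniform in that distribution. We remove these restrictions with a single matrix ensemble and a single $O(n^{2.1})$-time decoder, which depend only on the dimensions of the problem.

For every signal distribution, and every stationary ergodic source, of finite variance, reconstruction succeeds at all rates above the \emph{lower} information dimension. We also determine the exact threshold for robustness to noise. It lies between the upper information dimension and the upper MMSE dimension, our scheme attains it, and no linear scheme does better.

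The analysis holds at finite length. Each vector close to being $k$-sparse is stably recovered from $m\ge k+n^{0.995}$ measurements, up to an additive error $\exp(-n^{\Omega(1)})\|x\|$, with a stability constant that depends only on $k/n$ and $m/n$. Without noise, and under a mild separation condition, recovery is exact.
\end{abstract}

\section{Introduction and main results}

\subsection{Background and contributions}

A signal $x\in\reals^n$ is to be estimated from a matrix $A\in\reals^{m\times n}$ and the observations
\begin{equation}
y=Ax+w\,,
\end{equation}
where $w$ is noise of variance $\sigma^2$ per coordinate. Wu and Verd\'u \cite{WV10,WV12} related the smallest feasible rate $\delta=m/n$ to the R\'enyi information dimension of the law $p_X$ of the entries of $x$.

Following \cite{KP10,KMS12}, Donoho, Javanmard and Montanari \cite{DJM13} made this limit algorithmic, using spatially coupled Gaussian matrices and approximate message passing (AMP). Their main theorem states that the asymptotic mean square error vanishes with $\sigma$ if $\delta$ exceeds the upper information dimension $\ud(p_X)$. They also show that it is $O(\sigma^2)$ if $\delta$ exceeds the upper MMSE dimension $\uD(p_X)$.

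Section 1.3 of \cite{DJM13} lists four limitations. The decoder needs $p_X$, the guarantee is not uniform over sparse signals, it is only asymptotic, and the stability constant depends on $p_X$. Exact noiseless recovery is also left open. Later work achieved universality by exhaustive search \cite{JP17}, and efficient exact recovery for known nonsingular laws \cite{Yuan23}. The present paper treats all these points with one scheme.

\begin{description}
\item[Universality.] The matrix and the decoder use no information on the signal or on the noise level. Even so, at every noise level they attain the error bound that spatial coupling gives when the prior is known.
\item[Smaller rates.] Vanishing error holds above the lower information dimension. Robustness holds above a quantity $d^*$ with $\ud\le d^*\le\uD$, and is impossible below $d^*$.
\item[Sources with memory.] These results cover every stationary ergodic source of finite variance. No mixing assumption is made.
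\item[Finite length and uniformity.] We prove one stability bound for all approximately sparse signals, valid from $k+n^{0.995}$ measurements on. It yields exact recovery in the noiseless case.
\end{description}

Section~\ref{sec:construction} describes the scheme. Section~\ref{sec:key} derives the main results from four lemmas. The two central ones are proved in Sections~\ref{sec:SE} and~\ref{sec:wave}, and the remaining arguments are in the appendices.

\subsection{Formal statement of the results}

Throughout, logarithms are natural, norms are Euclidean, $n$ exceeds an absolute constant $n_0$, and
\[
K=\lfloor n^{1/120}\rfloor\,.
\]
For $n/K\le m\le 2n$, Section~\ref{sec:construction} defines a random matrix $A$, whose law depends only on $(m,n)$, and an estimate $\hx$. With high probability all columns of $A$ have norm $1+o(1)$. The estimate is computed from $y$ and the random ingredients of $A$ in $O(n^{2.1})$ real arithmetic operations. The pair $(x,w)$ is deterministic, or independent of $A$. (Rates above $2$ are of no concern, since least squares is then stable.)

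Let $\bX=(X_j)_{j\in\integers}$ be stationary with $\E X_0^2<\infty$, and let ${\bf Z}$ be an independent i.i.d.\ $\normal(0,1)$ sequence. Set
\[
\mmse(s)=\E\big\{(X_0-\E[X_0\,|\,\sqrt{s}\,\bX+{\bf Z}])^2\big\}\,,\qquad
\Info(s)=\frac12\int_0^s\mmse(u)\,\de u\,.
\]
A law $p_X$ on $\reals$ is identified with the corresponding i.i.d.\ process.

\begin{definition}
Let $\ld$ and $\ud$ be the lower and upper limits of $2\Info(s)/\log s$ as $s\to\infty$, and let $\uD=\limsup_{s\to\infty}s\,\mmse(s)$. The \emph{uniform information dimension} of $\bX$ is
\[
d^*=\inf\Big\{d\ge0:\ \sup_{0<s<s'}\big[2\Info(s')-2\Info(s)-d\log(s'/s)\big]<\infty\Big\}\,.
\]
\end{definition}

The definitions give $\ld\le\ud\le d^*\le\uD\le1$. For i.i.d.\ sources, $\ld$ and $\ud$ are R\'enyi's dimensions, and $\uD$ is the upper MMSE dimension of \cite{WV11}. In general, $\ld$ and $\ud$ are the information dimension rates of \cite{GK19}; see Appendix~\ref{app:info}.

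\begin{definition}\label{def:adm}
A sequence $\{(x(n),w(n))\}$ is \emph{admissible} with parameters $(\bX,\sigma^2,\delta)$ if $m/n\to\delta$, $\|w(n)\|^2/m\to\sigma^2$, $\sup_n\|x(n)\|^2/n<\infty$, and one of the following holds.
\begin{itemize}
\item[$(i)$] For each $\ell$, the empirical law of the windows of $\ell$ consecutive entries of $x(n)$ converges weakly to the law of $(X_1,\dots,X_\ell)$.
\item[$(ii)$] The process $\bX$ is i.i.d., and this convergence holds for $\ell=1$.
\end{itemize}
We write $\MSE=\limsup_{n\to\infty}\|\hx-x(n)\|^2/n$.
\end{definition}

Case $(ii)$ contains the converging sequences of \cite{DJM13}. By the ergodic theorem, case $(i)$ contains almost every trajectory of an ergodic source.

For $\sigma>0$, let $s_\sigma\in(0,\sigma^{-2}]$ be the smallest global minimizer of
\[
F_\sigma(s)=2\Info(s)+\delta(\sigma^2s-\log s)\,,
\]
and put ${\cal E}(\sigma^2)=\delta(s_\sigma^{-1}-\sigma^2)$. For i.i.d.\ sources, and under regularity conditions, ${\cal E}$ is the Bayes risk of the model with an i.i.d.\ Gaussian matrix \cite{RP19,BMDK20}. We do not use this fact.

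\begin{thm}\label{thm:main}
Let $\delta\in(0,2)$. For every admissible sequence with $\sigma>0$, almost surely $\MSE\le{\cal E}(\sigma^2)$. Moreover:
\begin{itemize}
\item[$(a)$] If $\delta>\ld$, then ${\cal E}(\sigma^2)\to0$ as $\sigma\to0$, and $\MSE=0$ almost surely when $\sigma=0$.
\item[$(b)$] If $\delta>d^*$, then ${\cal E}(\sigma^2)\le C(\bX,\delta)\,\sigma^2$ for all $\sigma>0$.
\item[$(c)$] If $\delta>\uD$, then $\limsup_{\sigma\to0}{\cal E}(\sigma^2)/\sigma^2\le\delta\uD/(\delta-\uD)$.
\end{itemize}
The same bounds hold for $\limsup_n\E\|\hx-x\|^2/n$ if the sequence is almost surely admissible and $(\|x\|^2+\|w\|^2)/n$ is uniformly integrable.
\end{thm}

The constant in $(c)$ is less than half of the constant $(4\delta-2\uD)/(\delta-\uD)$ of \cite{DJM13}. The threshold in $(b)$ cannot be lowered, even by a scheme that knows the source and has unlimited computing power.

\begin{thm}\label{thm:converse}
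Let $x=(X_1,\dots,X_n)$, let $w\sim\normal(0,\sigma^2I_m)$ be independent of $x$, and let $m/n\to\delta>0$. Suppose there are constants $B,C$ with the following property. For each $\sigma>0$, some random matrices independent of $(x,w)$ with $\E\|A\|_F^2\le Bn$, and some estimators $\widetilde x$, satisfy $\limsup_n\E\|\widetilde x-x\|^2/n\le C\sigma^2$. Then $\delta\ge d^*$.
\end{thm}

The finite-length result involves no source model. Let $\Sigma_{k,Q}\subseteq\reals^n$ consist of the vectors whose entries, with at most $k$ exceptions, take at most $Q$ distinct values. In particular, $\Sigma_{k,1}$ contains all $k$-sparse vectors.

\begin{thm}\label{thm:uniform}
There is an absolute constant $c_0$ for which the following holds. Let $k\ge0$, $k+n^{0.995}\le m\le2n$ and $1\le Q\le n^{0.001}$. For each $x\in\reals^n$ and $w\in\reals^m$, with probability at least $1-e^{-K}$,
\begin{equation}
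\|\hx-x\|^2\le C\,\Big(\dist(x,\Sigma_{k,Q})^2+\|w\|^2+e^{-K}\|x\|^2\Big)\,,
\end{equation}
where
\begin{equation}\label{eq:C}
\log C=c_0\Big(1+\frac{k+Q(Q-1)n}{m-k}\,\log\frac{4n}{m-k}\Big)\,.
\end{equation}
\end{thm}

\begin{coro}\label{coro:exact}
Let $w=0$ and $k+n^{0.995}\le m\le n$. Suppose all but $k$ entries of $x$ lie in a known set $\cA$ with $|\cA|\le n^{0.001}$. Suppose also that each point of $\cA$ is at distance more than $e^{-K/4}\|x\|$ from every other point of $\cA\cup\{x_1,\dots,x_n\}$. Then $x$ is recovered exactly in $O(n^3)$ operations, with probability at least $1-e^{-K}$.
\end{coro}

\subsection{Discussion}

{\bf Example 1 (Sparse signals).} Take $Q=1$, $k=\varepsilon n$ and any fixed $\delta>\varepsilon$. The constant $C$ then depends only on $(\varepsilon,\delta)$, whatever the nonzero entries are. The uniform guarantees for the Lasso and for minimax AMP \cite{DMM11,DJoM13} require $\delta$ to exceed a threshold of order $\varepsilon\log(1/\varepsilon)$ for small $\varepsilon$. At rates of that order, \eqref{eq:C} gives an absolute constant.

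\vspace{0.2cm}

{\bf Example 2 (Mixtures).} Let the entries be i.i.d.\ with finite variance. Suppose their law has mass $1-\varepsilon>0$ on a known finite set, and otherwise has an unknown bounded density. The separation condition then holds with probability tending to one. Corollary~\ref{coro:exact} gives exact recovery from $\varepsilon n+2n^{0.995}$ measurements.

\vspace{0.2cm}

{\bf Example 3 (Singular laws).} Let $X=\sum_{j\in P}b_j2^{-j}$, where the $b_j$ are fair bits and $P$ is a set of positive integers. By \eqref{eq:entropy},
\[
2\Info(4^r)=|P\cap[1,r]|\log4+O(1)\,.
\]
Hence $\ld$, $\ud$ and $d^*$ are the lower density, the upper density and the upper Banach density of $P$. Three choices of $P$ separate the thresholds.

If $P$ has lower density $0$ and upper density $1$, Theorem~\ref{thm:main}$(a)$ applies at every positive rate, while \cite{DJM13} requires $\delta>1$.

If $P$ has period $r^2$, with one run of length $r$ per period, then $d^*=1/r$. The growth of $\Info$ along a run forces $\uD\ge1-O(1/r)$. So the gain in part $(b)$ can also be nearly the whole unit interval.

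If $P$ has density zero and contains arbitrarily long runs, then $\ud=0$ and $d^*=1$. By Theorem~\ref{thm:converse}, robust linear sensing at the information dimension is therefore impossible in general.

\vspace{0.2cm}

The results have the following limitations.
\begin{itemize}
\item The exponents are not optimized and $n_0$ is enormous. We claim polynomial rates, not practical ones.
\item The decoder is a relative of AMP. We prove nothing new about the particular iteration of \cite{DJM13}.
\item The guarantees hold for each signal with high probability, not for all signals at once. The columns of $A$ are normalized, as in \cite{DJM13}, but its operator norm grows with $n$.
\item We prove no converse to Theorem~\ref{thm:main}$(a)$, and we leave open the case $\delta=d^*$.
\end{itemize}

\subsection{How does the decoder work?}

Spatial coupling cuts the signal into blocks. Blocks near the boundary receive extra measurements, and decoding spreads inward from there. To come within $n^{-c}$ of the optimal rate we run this process for polynomially many rounds. An analysis that loses a constant factor per round would be useless.

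Our decoder therefore keeps a growing \emph{subspace} for each block. The distance from the block to its subspace cannot increase, whatever is added. Each residual is orthogonalized against its predecessors before it is multiplied by the transposed matrix. Modulo the current subspace, the product is then exactly a multiple of the signal plus a fresh Gaussian vector. This identity does not rely on earlier rounds having gone as predicted, so errors do not compound.

Subspaces also give universality. We add to the subspace a family of features whose span nearly contains the output of every reasonable denoiser. A few reserved measurements, called \emph{pilots}, then locate the best point of the subspace by least squares.

\subsection{Further related work}

For a known i.i.d.\ prior, saturation of the coupled recursion at the minimizer of $F_\sigma$ is established in \cite{YJNP14,KRU15}; see also \cite{BMDK20,Tak22}. In that setting, bounds like those of Theorem~\ref{thm:main} can be derived from these works, with a coupling chosen for the given prior and noise level. Section~\ref{sec:wave} is a quantitative form of their potential argument. Our exponential coupling profile recalls the power allocation of \cite{JB14}. Finite-sample concentration for coupled AMP is proved in \cite{RHV21}, with constants that deteriorate rapidly in the number of iterations.

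Jalali and Poor \cite{JP17} give a universal decoder for bounded $\psi^*$-mixing sources, above a dimension that is at least $\ud$. Rezagah et al.\ \cite{RJEP17} reach the rate-distortion dimension through compression codes. Both decoders search exponentially large sets. Gutman and \'Spiewak \cite{GS25} prove a converse for regular $\psi^*$-mixing sources and i.i.d.\ Gaussian matrices. They record the extension of \cite{JP17} to all ergodic sources as open. Theorem~\ref{thm:main}$(a)$ gives such an extension in polynomial time, though for a different matrix ensemble.

Learning a denoiser from the data goes back to Robbins \cite{Rob51}. Universal and sliding-window denoisers are combined with uncoupled AMP in \cite{MZB16,MRB17}. For noiseless measurements, algebraic decoding \cite{PH08} and polarization \cite{Yuan23} offer other routes to exact recovery. The form of guarantee in Theorem~\ref{thm:uniform} is the `for each' $\ell_2/\ell_2$ guarantee, achieved with $O(k\log(n/k))$ measurements in \cite{GLPS12}.

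Our proof uses the conditioning method of \cite{Bol14,BM11}. Orthogonalized iterates appear in \cite{MW24}. Non-asymptotic Gaussian representations of first-order methods, close to Lemma~\ref{lem:gauss}, are developed in \cite{LW22,LW24,Ree25}. Reserving measurements for validation is an idea used in \cite{War09}. What we add is a decoder for which such a representation gives a monotone one-round inequality, valid for every signal.

\section{Matrix and algorithm construction}\label{sec:construction}

From now on $\delta=m/n$, except in asymptotic statements. The symbol $O(\cdot)$ hides absolute constants, and for vectors it refers to the norm. We write $P_V$ for the orthogonal projection onto $V$, and $P_V^\perp=I-P_V$. All parameters are fixed in Section~\ref{sec:param}.

\subsection{General matrix ensemble}

Pad $x$ with zeros to length $LN$ and cut it into \emph{words} of $K$ consecutive entries. Permute the words uniformly at random, and cut the result into blocks $x_{(i)}\in\reals^N$, for $i\in\Cols=\{1,\dots,L\}$. Let $\Rows=\{1-L_0,\dots,L+L_0\}$ and
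\[
W_j=\frac{1-q}{1+q}\,q^{|j|}\quad(j\in\integers)\,,\qquad\text{so that}\quad\sum_jW_j=1\,.
\]
Let $G_{ai}\in\reals^{M\times N}$, for $a\in\Rows$ and $i\in\Cols$, have i.i.d.\ $\normal(0,1)$ entries. Let $H_i^t,\widetilde H_i^t\in\reals^{m_0\times N}$, for $i\in\Cols$ and $1\le t\le T$, have i.i.d.\ $\normal(0,1/m_0)$ entries.

Define $A_0x\in\reals^m$ by stacking the vectors $\sum_i\sqrt{W_{a-i}/M}\,G_{ai}x_{(i)}$, $\beta H_i^tx_{(i)}$ and $\beta\widetilde H_i^tx_{(i)}$, and filling the remaining coordinates with zeros. The sensing matrix is $A=\Omega A_0$, where $\Omega$ is a Haar orthogonal matrix. All ingredients are independent.

The rotation serves only to spread the noise evenly. From $\Omega^*y$ the decoder reads off
\begin{equation}
y_a=\sum_{i\in\Cols}\sqrt{\frac{W_{a-i}}{M}}\,G_{ai}x_{(i)}+w_a\,,\qquad
p_i^t=H_i^tx_{(i)}+\omega_i^t\,,\qquad
\widetilde p_i^{\,t}=\widetilde H_i^tx_{(i)}+\widetilde\omega_i^t\,.
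\end{equation}
Here $w_a$, $\beta\omega_i^t$ and $\beta\widetilde\omega_i^t$ are subvectors of $\Omega^*w$. The vectors $p_i^t$ and $\widetilde p_i^{\,t}$ are the pilots.

\subsection{Denoisers and state evolution}

A \emph{tent} is a map $\chi$ acting on concatenations of words. It is specified by integers $\ell\ge0$ and $1\le h\le K$ with $2^{2\ell+1}\le K$, and by a point $(c_{-\ell},\dots,c_\ell)\in\integers^{2\ell+1}$. We set
\[
\chi(v)_j=\prod_{r=-\ell}^{\ell}\big(1-|hv_{j+r}-c_r|\big)_+
\]
if positions $j-\ell,\dots,j+\ell$ lie in one word, and $\chi(v)_j=0$ otherwise. A tent is Lipschitz with constant $h(2\ell+1)\le K^2$.

Let $\cF$ be the class of maps $f(v)=v+\sum_{r=1}^K\theta_r\chi_r(v)$, where the $\chi_r$ are tents and $|\theta_r|\le K$. Each $f\in\cF$ acts word by word, is $2K^4$-Lipschitz, and satisfies $\|f(v)-v\|_\infty\le K^2$.

\begin{definition}
For the padded vector $x$ and $Z\sim\normal(0,I_{LN})$, let
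\[
\risk^0_x(s)=\inf_{f\in\cF}\frac{\E\|f(\sqrt s\,x+Z)-\sqrt s\,x\|^2}{sLN}\,,\qquad
\risk_x(s)=\sup_{s'\ge s}\risk^0_x(s')\,.
\]
\end{definition}

The function $\risk_x$ is nonincreasing, and $\risk_x(s)\le1/s$. It plays the role of $\mmse$ for an individual vector.

For $v\in\reals^N$, let $\cD(v)$ be the span of $v$ and of the $J$ vectors $\chi(v)$ of largest norm. For fixed $(\ell,h,j)$, at most $K$ of the numbers $\chi(v)_j$ are nonzero, and their sum is at most one. Hence $\sum_\chi\|\chi(v)\|^2\le K^2N$, and every omitted tent has $\|\chi(v)\|\le K\sqrt{N/J}$. It follows that
\begin{equation}\label{eq:dict}
\dist\big(f(v),\cD(v)\big)\le K^3\sqrt{N/J}\qquad\text{for all }f\in\cF\,.
\end{equation}

The analysis uses the effective noise level
\begin{equation}
\tau^2=\frac{\|w\|^2}{m}+e^{-K}\,\frac{\|x\|^2}{n}\,.
\end{equation}
We assume $\tau>0$, since otherwise $\hx=x=0$. Let $\delta_0=M/N$. For bounded $\psi:\integers\to[0,\infty)$, the \emph{state evolution maps} are those of \cite{DJM13}, taken on the whole line:
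\begin{equation}\label{eq:SE}
\phi_a[\psi]=\tau^2+\frac1{\delta_0}\sum_{i\in\integers}W_{a-i}\psi_i\,,\qquad
s_i[\psi]=\sum_{a\in\integers}\frac{W_{a-i}}{\phi_a[\psi]}\,.
\end{equation}
The decoder never evaluates $\tau$, $\risk_x$ or these maps.

\subsection{General algorithm definition}

Start from the subspaces $V_i^1=\{0\}\subseteq\reals^N$ and $U_a^0=\{0\}\subseteq\reals^M$. In round $t=1,\dots,T$, carry out each step below for all $i\in\Cols$ and $a\in\Rows$.
\begin{enumerate}
\item Let $\hx_i^t$ be the minimizer of $\|p_i^t-H_i^tv\|$ over $v\in V_i^t$.
\item Form $r_a^t=y_a-\sum_i\sqrt{W_{a-i}/M}\,G_{ai}\hx_i^t$. Choose by a fixed rule a unit vector $u_a^t\perp U_a^{t-1}$ such that $r_a^t$ lies in $U_a^t=U_a^{t-1}+\reals u_a^t$.
\item With $b_i^t=\widetilde p_i^{\,t}-\widetilde H_i^t\hx_i^t$, compute
\[
z_{ai}^t=P_{V_i^t}^\perp G_{ai}^*u_a^t\,,\qquad
\ha_{ai}^t=\frac{\<\widetilde H_i^tz_{ai}^t,b_i^t\>}{\|b_i^t\|^2}\,.
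\]
\item Combine all rounds so far:
\[
\hs_i^{\,t}=\sum_{a\in\Rows}\sum_{l\le t}(\ha_{ai}^l)^2\,,\qquad
v_i^t=\frac{1}{\sqrt{\hs_i^{\,t}}}\sum_{a\in\Rows}\sum_{l\le t}\ha_{ai}^l\big(z_{ai}^l+\ha_{ai}^l\hx_i^l\big)\,.
\]
\item Set $V_i^{t+1}=V_i^t+\cD(v_i^t)$.
\end{enumerate}
A quotient with zero denominator is set to zero. The output $\hx$ is obtained from $(\hx_i^T)_{i\in\Cols}$ by undoing the permutation and the padding.

\subsection{Choices of parameters}\label{sec:param}

We take
\begin{gather*}
\eps=K^{-3},\quad q=1-\eps,\quad L_0=3K^4,\quad L=K^7,\quad T=3K^{11},\quad J=K^{12},\\
m_0=K^{58},\quad\beta=K^{-8},\quad N=K\Big\lceil\frac{n}{KL}\Big\rceil,\quad
M=\Big\lfloor\frac{m-2LTm_0}{|\Rows|}\Big\rfloor\,.
\end{gather*}
There are $6K^{76}$ pilot rows and fewer than $K^8$ padded entries. We also have
\[
N\ge K^{113},\qquad M\ge K^{111},\qquad |\Rows|T\le4K^{18},\qquad(1-O(\eps))\,\delta\le\delta_0\le\delta\,.
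\]
The right side of \eqref{eq:dict} equals $\eps\sqrt N$. For $i\in\Cols$,
\begin{equation}\label{eq:tail}
\sum_{a\notin\Rows}W_{a-i}\le q^{L_0}\le e^{-3K}\,.
\end{equation}

Since $T\beta^2=3K^{-5}$, chi-square concentration shows that all columns of $A$ have norm $1+O(\eps)$ with probability at least $1-e^{-K}$. Products with the matrices $G_{ai}$ and $\Omega$ cost $O(Tn^2)=O(n^{2.1})$ operations. All other steps cost $O(nK^{100})$ in total.

The achievability results all follow from one explicit statement.

\begin{thm}\label{thm:explicit}
Let $n/K\le m\le2n$, and fix $x$ and $w$. With probability at least $1-e^{-K}$, there is $s_*\in(0,\tau^{-2}]$ such that
\begin{gather}
\frac1n\|\hx-x\|^2\le\delta\Big(\frac{1+\eps}{s_*}-\tau^2\Big)\,,\label{eq:err}\\
\int_{s_*}^s\risk_x(u)\,\de u\ge\delta\int_{s_*}^s\Big(\frac1u-\tau^2\Big)\de u-\frac1K
\qquad\text{for all }s\in[s_*,\tau^{-2}]\,.\label{eq:pot}
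\end{gather}
\end{thm}

\section{Key lemmas and proof of the main theorems}\label{sec:key}

Let $e_i^t=P_{V_i^t}^\perp x_{(i)}$. Set $\psi_i^t=\|e_i^t\|^2/N$ for $i\in\Cols$, and $\psi_i^t=0$ for $i\notin\Cols$. Write $\phi_a^t=\phi_a[\psi^t]$ and $s_i^t=s_i[\psi^t]$.

The subspaces grow, so $\psi_i^t$ is nonincreasing in $t$ and $s_i^t$ is nondecreasing in $t$. Since $\psi_i^t\le Le^K\tau^2$ and $\delta_0\ge1/(2K)$,
\begin{equation}\label{eq:range}
\tau^2+\delta_0^{-1}\max_i\psi_i^t\le e^{2K}\tau^2\,,\qquad e^{-2K}\tau^{-2}\le s_i^t\le\tau^{-2}\,.
\end{equation}

The first lemma says that each round does essentially as well as one step of state evolution, started from the errors actually present.

\begin{lemma}\label{lem:SE}
There is an absolute constant $c$ such that, with probability at least $1-e^{-K}$, for all $i\in\Cols$ and $t\le T$,
\begin{align}
\|\hx_i^t-x_{(i)}\|^2&\le N\big[(1+\eps)\psi_i^t+\eps\delta_0\tau^2\big]\,,\label{eq:fit}\\
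\psi_i^{t+1}&\le\risk_x\big((1-c\eps)s_i^t\big)+c\eps/s_i^t\,.\label{eq:step}
\end{align}
\end{lemma}

The second lemma restricts the profiles at which state evolution can stall.

\begin{lemma}\label{lem:wave}
Let $\Lambda:(0,\infty)\to[0,\infty)$ be nonincreasing. Let $\psi\ge0$ have finite support and satisfy $\psi_i\le\Lambda(s_i[\psi])$ for all $i$. Put $s_*=(\tau^2+\delta_0^{-1}\max_i\psi_i)^{-1}$. Then
\[
\int_{s_*}^s\Lambda(qu)\,\de u\ge\delta_0\int_{s_*}^s\Big(\frac1u-\tau^2\Big)\de u
\qquad\text{for all }s\in[s_*,\tau^{-2}]\,.
\]
\end{lemma}

The last two lemmas concern denoising only. They are proved in Appendix~\ref{app:risk}.

\begin{lemma}\label{lem:sparse}
In the setting of Theorem~\ref{thm:uniform}, let $\nu=(m-k)/(8n)$. For $x^\circ\in\Sigma_{k,Q}$ and $0<s_1<s_2$,
\[
\int_{s_1}^{s_2}\risk_x(u)\,\de u\le(\delta-5\nu)\log\frac{s_2}{s_1}+\frac{16s_2}{n}\|x-x^\circ\|^2
+O\Big(\nu+\Big(\frac kn+Q(Q-1)\Big)\log\frac1\nu\Big)\,.
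\]
\end{lemma}

\begin{lemma}\label{lem:limit}
For an admissible sequence and every $s>0$, $\limsup_n\risk_{x(n)}(s)\le\mmse(s)$.
\end{lemma}

\begin{proof}[Proof (Theorem \ref{thm:explicit})]
Work on the event of Lemma~\ref{lem:SE}. By \eqref{eq:range}, the sum $\sum_{i\in\Cols}\log s_i^t$ grows by at most $2KL\le(T-1)\eps$ in total, and each summand is nondecreasing. Hence for some $t<T$ we have $s_i^{t+1}\le e^\eps s_i^t$ for all $i\in\Cols$.

By \eqref{eq:step}, the profile $\psi=\psi^{t+1}$ satisfies the hypothesis of Lemma~\ref{lem:wave} with
\[
\Lambda(u)=\risk_x((1-c'\eps)u)+c'\eps/u\,,
\]
for an absolute constant $c'$. Let $s_*$ be given by that lemma. For $s\in[s_*,\tau^{-2}]$ we have $\log(s/s_*)\le2K$, by \eqref{eq:range}. Put $\mu=q(1-c'\eps)=1-O(\eps)$. Using $\risk_x(u)\le1/u$, we get
\[
\int_{s_*}^s\Lambda(qu)\,\de u\le\frac1\mu\int_{\mu s_*}^{\mu s}\risk_x(u)\,\de u+O(\eps K)
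\le\int_{s_*}^s\risk_x(u)\,\de u+O(\eps K)\,.
\]
Replacing $\delta_0$ by $\delta$ in Lemma~\ref{lem:wave} costs another $O(\eps K)$. Since $\eps K=K^{-2}$, this proves \eqref{eq:pot}.

Finally, $\psi_i^T\le\psi_i\le\delta_0(s_*^{-1}-\tau^2)$. Summing \eqref{eq:fit} over $i$ and using $LN\delta_0\le m$ gives \eqref{eq:err}.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:uniform})]
Let $x^\circ$ be a nearest point to $x$ in $\Sigma_{k,Q}$, which is a finite union of subspaces. Put $s=(\tau^2+\|x-x^\circ\|^2/m)^{-1}$. If $s_*<s$, then \eqref{eq:pot} and Lemma~\ref{lem:sparse} give
\[
5\nu\log\frac s{s_*}\le18\delta+O\Big(\nu+\Big(\frac kn+Q(Q-1)\Big)\log\frac1\nu\Big)\,.
\]
Here we used $\tau^2s\le1$, $s\|x-x^\circ\|^2\le m$ and $1/K\le\delta$. Since $\delta=k/n+8\nu$, for $c_0$ large enough we obtain
\begin{equation}\label{eq:sstar}
\frac1{s_*}\le\frac C4\Big(\tau^2+\frac{\|x-x^\circ\|^2}{m}\Big)\,.
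\end{equation}
This also holds if $s_*\ge s$. By \eqref{eq:err}, $\|\hx-x\|^2\le2m/s_*$, and the claim follows.
\end{proof}

\begin{proof}[Proof (Corollary \ref{coro:exact})]
Here $\log C=O(n^{0.007}\log n)=o(K)$. Theorem~\ref{thm:uniform} therefore gives $\|\hx-x\|\le\rho$, where $\rho=e^{-K/4}\|x\|/2$. If $x_j\in\cA$, then $\dist(\hx_j,\cA)\le\rho$ and rounding $\hx_j$ to $\cA$ returns $x_j$. If $x_j\notin\cA$, then $\dist(\hx_j,\cA)>\rho$.

Let $m'=|\Rows|M$, so that $k\le m'\le n$. Treat as unknown the $m'$ coordinates of $\hx$ farthest from $\cA$, and round the others. The rounded values are correct. The measurements $(y_a)$ now form a square linear system for the unknowns. Since all $W_j$ are positive, almost surely every such system is invertible.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:main})]
By Borel--Cantelli, almost surely \eqref{eq:err} and \eqref{eq:pot} hold for all large $n$. We have $\tau^2\to\sigma^2$. By \eqref{eq:sstar} with $k=0$ and $Q=1$, the numbers $s_*=s_*(n)$ stay bounded away from zero.

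Let $s_\infty\in(0,\sigma^{-2}]$ be a limit point of $s_*(n)$, where $\sigma^{-2}=\infty$ if $\sigma=0$. Pass to the limit in \eqref{eq:pot}, using Lemma~\ref{lem:limit} and the reverse Fatou lemma with dominating function $1/u$. This gives
\begin{equation}\label{eq:Fmin}
F_\sigma(s_\infty)\le F_\sigma(s)\qquad\text{whenever }s_\infty<s<\sigma^{-2}\,.
\end{equation}
Suppose $\sigma>0$. If $s_\infty<s_\sigma$, letting $s\uparrow s_\sigma$ would make $s_\infty$ a smaller global minimizer. Hence $s_\infty\ge s_\sigma$, and \eqref{eq:err} gives $\MSE\le{\cal E}(\sigma^2)$.

$(a)$ If $\delta>\ld$, then $\liminf_{s\to\infty}F_0(s)=-\infty$. For $\sigma=0$, \eqref{eq:Fmin} thus forces $s_\infty=\infty$, so $\MSE=0$. For any fixed $s$ we also have $-\delta\log s_\sigma\le F_\sigma(s_\sigma)\le F_\sigma(s)$, and $F_\sigma(s)\to F_0(s)$ as $\sigma\to0$. Hence $s_\sigma\to\infty$ and ${\cal E}(\sigma^2)\to0$.

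$(b)$ Choose $d<\delta$ for which the supremum in the definition of $d^*$ has a finite value $B$. The inequality $F_\sigma(s_\sigma)\le F_\sigma(\sigma^{-2})$ gives
\[
(\delta-d)\log\frac{1}{\sigma^2s_\sigma}\le B+\delta\,.
\]
So $1/s_\sigma$ is at most a constant times $\sigma^2$.

$(c)$ The right derivative of $F_\sigma$ at $s_\sigma$ is nonnegative, and $\mmse$ is nonincreasing. Hence ${\cal E}\le\mmse(s_\sigma)$. Since $s_\sigma\to\infty$ and $1/s_\sigma=\sigma^2+{\cal E}/\delta$, we get ${\cal E}\le(\uD+o(1))(\sigma^2+{\cal E}/\delta)$, which is the claim.

It remains to treat the expected error. On the event of Theorem~\ref{thm:explicit}, the bound of Theorem~\ref{thm:uniform} with $k=0$ and $Q=1$ makes the error uniformly integrable. The reverse Fatou lemma applies to this part.

For the complementary event, note that $\|\hx_i^T\|\le\|p_i^T\|/\varsigma$, where $\varsigma$ is the least singular value of $H_i^T$ on $V_i^T$. This subspace is independent of $H_i^T$ and has dimension at most $m_0/2$. The standard lower tail bound for Gaussian matrices \cite{CD05} then gives $\E\varsigma^{-8}=O(1)$. By Cauchy--Schwarz, the complementary event contributes at most $n^{O(1)}e^{-K/2}\,\E(\|x\|^2+\|w\|^2)$, which tends to zero.
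\end{proof}

Theorem~\ref{thm:converse} is independent of the construction and is proved in Appendix~\ref{app:info}.

\section{State evolution at finite length: Proof of Lemma \ref{lem:SE}}\label{sec:SE}

\subsection{Outline}

We first express all products with the matrices $G_{ai}$ through independent Gaussian vectors. We then list five concentration events. On their intersection the rest of the proof is deterministic, and needs no induction on $t$.

Put $\kappa=K^{-16}$. A linear map $B$ is a \emph{$\kappa$-isometry} on a subspace if $|\<Bu,Bv\>-\<u,v\>|\le\kappa\|u\|\|v\|$ for all $u,v$ in it. We use four standard facts.
\begin{itemize}
\item[(F1)] For $d\le p$, the singular values of a standard Gaussian $p\times d$ matrix lie within $\sqrt d+r$ of $\sqrt p$, except with probability $2e^{-r^2/2}$ \cite{DS01}.
\item[(F2)] A $1$-Lipschitz function of a standard Gaussian vector exceeds its mean by $r$ with probability at most $e^{-r^2/2}$ \cite{DS01}.
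\item[(F3)] A sum of $p$ terms, drawn without replacement from a population in $[0,B]$, exceeds its mean by $r$ with probability at most $e^{-2r^2/(pB^2)}$ \cite{Hoe63}.
\item[(F4)] For a uniform unit vector in $\reals^m$ and $0<r\le1$, the squared norm of $p$ given coordinates exceeds $(1+r)p/m$ with probability at most $e^{-r^2p/12}$ \cite{DG03}.
\end{itemize}

\subsection{A Gaussian representation}

Let $S_i^0=\{0\}$ and $S_i^t=V_i^t+\reals x_{(i)}$. In round $t$, extend the current orthonormal basis of $S_i^{t-1}$ to one of $S_i^t$, by a fixed rule. List the new basis vectors as $\xi_{i,t,r}$, for $1\le r\le J+1$, filling unused places with zero vectors. Each block has $T(J+1)\le K^{24}$ places in all.

\begin{lemma}\label{lem:gauss}
On an extension of the probability space there are standard Gaussian vectors $\gamma_{a,i,t,r}\in\reals^M$ and $g_{ai}^t\in\reals^N$ such that
\begin{equation}\label{eq:rep}
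G_{ai}\xi_{i,t,r}-\gamma_{a,i,t,r}\in U_a^{t-1}\quad\text{if }\xi_{i,t,r}\ne0\,,\qquad
G_{ai}^*u_a^t-g_{ai}^t\in S_i^t\,.
\end{equation}
They are mutually independent, and independent of the permutation and of $\Omega$. Further, $\gamma_{a,i,t,r}$ is independent of $(u_a^l)_{l<t}$, and $g_{ai}^t$ is independent of $S_i^t$.
\end{lemma}

\begin{proof}
Condition on the permutation, on $\Omega$ and on the pilot matrices. In round $t$, reveal the products $G_{ai}\xi_{i,t,r}$ one at a time. Together with the past, they determine $y_a$, $r_a^t$ and $u_a^t$, because $x_{(i)}$ and $\hx_i^t$ lie in $S_i^t$. Next reveal the products $G_{ai}^*u_a^t$ one at a time. They determine all the $V_i^{t+1}$. Thus every vector by which we multiply is a function of what was revealed earlier.

At any stage, let $U$ and $S$ be the spans of the vectors already applied to $G_{ai}$ on the left and on the right. We claim that, given the past, the matrices $P_U^\perp G_{ai}P_S^\perp$ are independent standard Gaussian maps from $S^\perp$ to $U^\perp$. This holds at the start. Each step reveals one row or column of one such map, in an orthonormal basis determined by the past. Hence the claim is preserved.

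For a product $G_{ai}\xi$ with $\xi\neq0$, set $\gamma=P_U^\perp G_{ai}\xi+P_U\gamma'$, where $\gamma'$ is a fresh standard Gaussian vector. If $\xi=0$, set $\gamma=\gamma'$. For a product $G_{ai}^*u$, set $g=P_S^\perp G_{ai}^*u+P_Sg'$, with $g'$ fresh. Each new vector is standard Gaussian conditionally on the whole past, and the order of the steps is deterministic. All assertions follow.
\end{proof}

Define the linear map $\Gamma_{ai}:S_i^T\to\reals^M$ by $\Gamma_{ai}\xi_{i,t,r}=\gamma_{a,i,t,r}$ on the basis vectors. By \eqref{eq:rep},
\begin{equation}\label{eq:Gamma}
(G_{ai}-\Gamma_{ai})\,S_i^t\subseteq U_a^{t-1}\,.
\end{equation}
For $\theta\in\reals^{\Rows\times\{1,\dots,T\}}$, write $g_i(\theta)=\sum_{a,l}\theta_a^lg_{ai}^l$.

\subsection{The good event}

\begin{lemma}\label{lem:good}
With probability at least $1-e^{-K}$, the following hold for all values of the indices.
\begin{itemize}
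\item[{\rm(G1)}] $\|w_a\|^2\le(1+\eps)M\tau^2$, and $\|\omega_i^t\|,\|\widetilde\omega_i^t\|\le\kappa\tau\sqrt{\eps N}$.
\item[{\rm(G2)}] $H_i^t$ is a $\kappa$-isometry on $S_i^t$, and $\widetilde H_i^t$ is a $\kappa$-isometry on $S_i^t+\spn\{z_{ai}^t:a\in\Rows\}$.
\item[{\rm(G3)}] Let $\bar w_a=w_a/\|w_a\|$, or a fixed unit vector if $w_a=0$. The matrix $B_a$ with columns $\bar w_a$ and $(\gamma_{a,i,t,r}/\sqrt M)_{i,t,r}$ is a $\kappa$-isometry.
\item[{\rm(G4)}] $|\<u_a^l,\gamma_{a,i,t,r}\>|\le K$ for $l<t$. Also $\|P_{S_i^t}g_{ai}^t\|\le\kappa\sqrt N$, and $\|g_i(\theta)\|\le2\sqrt N\|\theta\|$ for all $\theta$.
\item[{\rm(G5)}] For every unit vector $\theta$ and every $s$ with $\frac12e^{-2K}\le s\tau^2\le1/\eps$, some $f\in\cF$ satisfies
\[
\big\|f\big(\sqrt s\,x_{(i)}+g_i(\theta)\big)-\sqrt s\,x_{(i)}\big\|^2\le N\big(s\,\risk_x(s)+O(\eps)\big)\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
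The indices take $K^{O(1)}$ values. It therefore suffices to bound each failure probability by $O(e^{-K^2/2})$.

(G1) follows from (F4). For the pilots it gives $\|\omega_i^t\|\le\sqrt{2m_0}\,\tau/\beta=\sqrt2K^{37}\tau$, whereas $\kappa\sqrt{\eps N}\ge K^{39}$.

In (G2), each subspace is determined before the corresponding pilot is used, so it is independent of that pilot matrix. Its dimension is at most $K^{24}$, and $\sqrt{K^{24}/m_0}=\kappa/K$. Apply (F1) with $r=K$.

For (G3), there are at most $K^{31}$ Gaussian columns, and $M\ge K^{111}$. Apply (F1) to these columns. Their inner products with $\bar w_a$ form an $\normal(0,I/M)$ vector, whose norm is at most $\kappa/K$ by (F2).

(G4) follows from the independence statements of Lemma~\ref{lem:gauss}, with (F1) and (F2). Here we use $\dim S_i^t\le K^{24}$ and $|\Rows|T\le4K^{18}$.

For (G5), cover the range of $s$ by a geometric grid of ratio $1+e^{-2K}$, and take a $1/n$-net of the unit sphere. There are at most $\exp(K^{19})$ pairs $(s',\theta')$ of a grid point and a net point. For each $s'$ fix $f\in\cF$, depending only on $(x,s')$, with
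\[
\E\|f(\sqrt{s'}x+Z)-\sqrt{s'}x\|^2\le LN\big(s'\risk_x(s')+\eps\big)\,.
\]
The left side is a sum over words, with terms in $[0,4K^5]$. Block $i$ is a uniform sample of $N/K$ words. By (F3), its share is at most $N(s'\risk_x(s')+2\eps)$, except with probability $\exp(-N/(8K^{15}))$.

Given the permutation, $g_i(\theta')$ is standard Gaussian. By (F2), except with probability $\exp(-N/(8K^{14}))$,
\[
\big\|f\big(\sqrt{s'}x_{(i)}+g_i(\theta')\big)-\sqrt{s'}x_{(i)}\big\|
\le\sqrt{N(s'\risk_x(s')+2\eps)}+\eps\sqrt N\,.
\]
Both estimates survive the union bound over $(s',\theta')$.

Given $(s,\theta)$, round $s$ up to the grid and $\theta$ to the net. By $\|x\|^2\le ne^K\tau^2$ and (G4), the vectors $\sqrt s\,x_{(i)}$ and $g_i(\theta)$ each move by at most $1$. The norm on the left thus changes by $O(K^4)\le\eps\sqrt N$. Finally, $s'\risk_x(s')\le s\,\risk_x(s)+e^{-2K}$ and $s\,\risk_x(s)\le1$. Squaring gives (G5).
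\end{proof}

\subsection{Analysis of one round}

Assume (G1)--(G5). Fix a block $i$, and omit the subscript $i$ where no confusion can arise.

\paragraph{The least squares fit.}
Let $\zeta^t=\hx_i^t-P_{V^t}x_{(i)}$. Then $\zeta^t\in V^t$ and $x_{(i)}-\hx_i^t=e^t-\zeta^t$. The normal equations give $\|H^t\zeta^t\|^2=\<H^t\zeta^t,H^te^t+\omega^t\>$. Since $\zeta^t\perp e^t$, (G1) and (G2) imply
\begin{equation}\label{eq:zeta}
\|\zeta^t\|\le2\kappa\big(\|e^t\|+\tau\sqrt{\eps N}\big)\,.
\end{equation}
As $8\kappa^2\le\min(\eps,\delta_0)$, Pythagoras' theorem gives \eqref{eq:fit}.

We turn to \eqref{eq:step}. Fix $t$ and write $s=s_i^t$. If $\psi_i^t\le\eps/s$, the claim follows from $\psi_i^{t+1}\le\psi_i^t$. So we may assume that
\begin{equation}\label{eq:active}
\|e^l\|^2\ge\|e^t\|^2>\eps N/s\ge\eps N\tau^2\qquad\text{for all }l\le t\,.
\end{equation}
Then $\|\zeta^l\|\le4\kappa\|e^l\|$ by \eqref{eq:zeta}, and $\|\widetilde\omega^l\|\le\kappa\|e^l\|$ by (G1).

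\paragraph{The effective observation.}
For $l\le t$, put $\te^l=e^l/\|e^l\|^2$. This vector lies in $S^l$, is orthogonal to $V^l$, and satisfies $\<\te^l,x_{(i)}\>=1$. Define
\[
\alpha_a^l=\<u_a^l,G_{ai}\te^l\>=\<u_a^l,\Gamma_{ai}\te^l\>\,,
\]
where the second equality uses \eqref{eq:Gamma}. Since $S^l$ is the orthogonal sum of $V^l$ and $\reals e^l$, \eqref{eq:rep} gives the exact identity
\begin{equation}\label{eq:z}
z_a^l=\alpha_a^le^l+P_{S^l}^\perp g_a^l\,.
\end{equation}
By (G3) and $M\le2N$, we have $|\alpha_a^l|\,\|e^l\|\le2\sqrt N$. With (G4), this gives $\|z_a^l\|\le4\sqrt N$.

Next, $b^l=\widetilde H^le^l+O(\kappa\|e^l\|)$. By (G2),
\[
\<\widetilde H^lz_a^l,b^l\>=\alpha_a^l\|e^l\|^2+O(\kappa\sqrt N\|e^l\|)\,,\qquad
\|b^l\|^2=(1+O(\kappa))\|e^l\|^2\,.
\]
Therefore
\begin{equation}\label{eq:alpha}
|\ha_a^l-\alpha_a^l|=O\big(\kappa\sqrt N/\|e^l\|\big)\,.
\end{equation}
Substituting $\hx_i^l=x_{(i)}-e^l+\zeta^l$ and using \eqref{eq:z}, we find
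\[
z_a^l+\ha_a^l\hx_i^l-\ha_a^lx_{(i)}-g_a^l
=(\alpha_a^l-\ha_a^l)e^l+\ha_a^l\zeta^l-P_{S^l}g_a^l=O(\kappa\sqrt N)\,.
\]

Write $\hs=\hs_i^{\,t}$, which is positive by \eqref{eq:snr} below. Let $\theta_a^l=\ha_a^l/\sqrt{\hs}$ for $l\le t$, and $\theta_a^l=0$ for $l>t$. This is a unit vector with at most $4K^{18}$ entries. By Cauchy--Schwarz,
\begin{equation}\label{eq:v}
v^t=\sqrt{\hs}\,x_{(i)}+g_i(\theta)+O(K^{-7}\sqrt N)\,.
\end{equation}

\paragraph{Its signal-to-noise ratio.}
We claim that
\begin{equation}\label{eq:snr}
\hs\ge(1-O(\eps))\,s\,.
\end{equation}
The vector $\te^t-\te^l$ is orthogonal to $V^l$ and to $x_{(i)}$, hence to $S^l$. So it is a combination of basis vectors from rounds after $l$, and its norm is at most $\|\te^t\|$. By (G4) and Cauchy--Schwarz,
\[
|\<u_a^l,\Gamma_{ai}(\te^t-\te^l)\>|\le K^{13}/\|e^t\|\le\kappa\sqrt N/\|e^t\|\,.
\]
Together with \eqref{eq:alpha}, this gives $\ha_a^l=\<u_a^l,\Gamma_{ai}\te^t\>+O(\kappa\sqrt N/\|e^t\|)$. The vectors $(u_a^l)_{l\le t}$ are an orthonormal basis of $U_a^t$. The triangle inequality therefore yields
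\begin{equation}\label{eq:proj}
\sqrt{\hs}\ge\Big(\sum_{a\in\Rows}\|P_{U_a^t}\Gamma_{ai}\te^t\|^2\Big)^{1/2}-O\big(K^{-7}\sqrt N/\|e^t\|\big)\,.
\end{equation}

To bound each projection from below, we test it against
\[
\widetilde r_a=w_a+\sum_{j\in\Cols}\sqrt{W_{a-j}/M}\;\Gamma_{aj}(x_{(j)}-\hx_j^t)\,.
\]
By \eqref{eq:Gamma}, $\widetilde r_a-r_a^t\in U_a^{t-1}$, so $\widetilde r_a\in U_a^t$. Express the vectors of each $S_j^t$ in the basis $(\xi_{j,l,r})$. Then $\widetilde r_a=B_a\eta$ and $\Gamma_{ai}\te^t=B_a\eta'$, where
\[
\eta=\Big(\|w_a\|,\ \big(\sqrt{W_{a-j}}\,(x_{(j)}-\hx_j^t)\big)_{j\in\Cols}\Big)\,,
\]
and $\eta'$ equals $\sqrt M\,\te^t$ in block $i$ and zero elsewhere.

Since $\hx_i^t\in V^t$, we have $\<\eta,\eta'\>=\sqrt{MW_{a-i}}$. By (G1) and \eqref{eq:fit}, we have $\|\eta\|^2\le(1+2\eps)M\phi_a^t$. Hence (G3) gives
\[
\|P_{U_a^t}\Gamma_{ai}\te^t\|\ge\frac{|\<B_a\eta,B_a\eta'\>|}{\|B_a\eta\|}
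\ge\frac{\<\eta,\eta'\>-\kappa\|\eta\|\|\eta'\|}{\sqrt{1+\kappa}\,\|\eta\|}
\ge(1-2\eps)\sqrt{\frac{W_{a-i}}{\phi_a^t}}-\frac{\kappa\sqrt M}{\|e^t\|}\,.
\]
Inserting this in \eqref{eq:proj}, we obtain
\[
\sqrt{\hs}\ge(1-2\eps)\Big(\sum_{a\in\Rows}\frac{W_{a-i}}{\phi_a^t}\Big)^{1/2}-O\big(K^{-7}\sqrt N/\|e^t\|\big)\,.
\]
By \eqref{eq:tail} and \eqref{eq:range}, the sum is at least $(1-e^{-K})s$. By \eqref{eq:active}, the error term is $O(K^{-7}\sqrt{s/\eps})=O(\eps\sqrt s)$. This proves \eqref{eq:snr}.

\paragraph{Denoising.}
Suppose first that $\hs\tau^2>1/\eps$. Since $v^t\in V^{t+1}$, \eqref{eq:v} and (G4) give $\psi_i^{t+1}\le9/\hs\le9\eps/s$.

Otherwise, by \eqref{eq:range} and \eqref{eq:snr}, (G5) applies to $(\hs,\theta)$. Let $f$ be the denoiser it provides. Use \eqref{eq:dict}, then \eqref{eq:v} and the Lipschitz bound on $f$:
\[
\sqrt{\hs}\,\|e^{t+1}\|\le\|f(v^t)-\sqrt{\hs}\,x_{(i)}\|+\eps\sqrt N
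\le\sqrt{N\big(\hs\,\risk_x(\hs)+O(\eps)\big)}+O(\eps\sqrt N)\,.
\]
Since $\hs\,\risk_x(\hs)\le1$, squaring gives $\psi_i^{t+1}\le\risk_x(\hs)+O(\eps)/\hs$. Now \eqref{eq:step} follows from \eqref{eq:snr} and the monotonicity of $\risk_x$. \qed

\section{Analysis of state evolution: Proof of Lemma \ref{lem:wave}}\label{sec:wave}

We replace $\psi$ by a monotone profile and compare it with its shift by one block. The exponential form of $W$ controls the cost of this shift, independently of $\Lambda$ and $\tau$.

Let $s$ be a minimizer on $[s_*,\tau^{-2}]$ of the continuous function
\[
\Phi(s)=\int_{s_*}^s\Big[\Lambda(qu)-\delta_0\Big(\frac1u-\tau^2\Big)\Big]\de u\,.
\]
It suffices to show that $\Phi(s)\ge0$. Put $\psi_-=\delta_0(1/s-\tau^2)$, so that $0\le\psi_-\le\max_i\psi_i$. We have
\begin{equation}\label{eq:floor}
\psi_-\le\Lambda(qu)\qquad\text{for all }u\le s\,.
\end{equation}
This is trivial if $s=\tau^{-2}$. Otherwise it holds because the right derivative of $\Phi$ at $s$ is nonnegative and $\Lambda$ is nonincreasing.

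Define
\[
\bar\psi_i=\max\Big(\psi_-,\ \max_{j\le i}\psi_j\Big)\,,\qquad b_a=\frac1{\phi_a[\bar\psi]}\,,\qquad\bar s_i=s_i[\bar\psi]\,.
\]
The profile $\bar\psi$ is nondecreasing, with limits $\psi_-$ and $\max_i\psi_i$. Hence $(b_a)$ and $(\bar s_i)$ are nonincreasing, with limit $s$ at $-\infty$ and limit $s_*$ at $+\infty$.

For $j\le i$ we have $s_j[\psi]\ge\bar s_j\ge\bar s_i$, so $\psi_j\le\Lambda(\bar s_i)$. Also, $qW_{j+1}\le W_j$ for all $j$, which gives $q\bar s_{i-1}\le\bar s_i$. Combining these facts with \eqref{eq:floor}, we get
\[
\bar\psi_i\le\Lambda(qu)\qquad\text{for all }u\in[\bar s_i,\bar s_{i-1}]\,.
\]
All terms below are nonnegative, so the sums may be exchanged:
\begin{align*}
\int_{s_*}^s\Lambda(qu)\,\de u
&\ge\sum_i\bar\psi_i(\bar s_{i-1}-\bar s_i)
=\sum_i\bar\psi_i\sum_aW_{a-i}(b_{a-1}-b_a)\\
&=\sum_a\delta_0\Big(\frac1{b_a}-\tau^2\Big)(b_{a-1}-b_a)
\ge\delta_0\int_{s_*}^s\Big(\frac1u-\tau^2\Big)\de u\,.
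\end{align*}
Thus $\Phi(s)\ge0$. \qed

\appendix

\section{Proofs of Lemmas \ref{lem:sparse} and \ref{lem:limit}}\label{app:risk}

\begin{proof}[Proof (Lemma \ref{lem:sparse})]
Let $\cA$ be a set of $Q$ values containing all but $k$ entries of $x^\circ$. Let $\cI$ consist of the exceptional and the padded positions, so $|\cI|\le k+K^8$. With $\Delta_j=\dist(x_j,\cA)$, we have $\sum_{j\notin\cI}\Delta_j^2\le\|x-x^\circ\|^2$.

Note that $n^{-0.005}/8\le\nu\le1/4$. Choose $\lambda\ge2$ with $\lambda^2=O(\log(1/\nu))$ and
\[
\E\big\{(|Z|+\lambda+1)^2\,{\bf 1}(|Z|>\lambda/2)\big\}\le\nu\,,\qquad Z\sim\normal(0,1)\,.
\]

Fix $s>0$. For $p\in\integers$, let $\pi(p)$ be a nearest point of $\sqrt s\,\cA$. Put $\theta_p=\pi(p)-p$ if $|\pi(p)-p|\le\lambda+1$, and $\theta_p=0$ otherwise. Consider the coordinatewise map
\[
f(v)=v+\sum_p\theta_p\,(1-|v-p|)_+\,.
\]
It uses at most $Q(2\lambda+3)\le K$ tents, so it belongs to $\cF$. It satisfies $|f(v)-v|\le\lambda+1$, and $f(v)=v$ when $\dist(v,\sqrt s\,\cA)\ge\lambda+2$.

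Call $s$ \emph{critical} if two points of $\sqrt s\,\cA$ are at a distance in $(\nu,2\lambda+2]$. Suppose $s$ is not critical, and $|v-c|\le\lambda$ for some $c\in\sqrt s\,\cA$. Then $f(v)$ is a convex combination of the points $\pi(p)$ with $|p-v|<1$. Each of them is within $2\lambda+2$ of $c$, hence within $\nu$ of $c$. So $|f(v)-c|\le\nu$.

Let $D_j=\sqrt s\,\Delta_j$ and $\rho_j=\E\{(f(\sqrt s\,x_j+Z)-\sqrt s\,x_j)^2\}$. For noncritical $s$, the properties above give
\[
\rho_j\le
\begin{cases}
(D_j+\nu)^2+\nu&\text{if }D_j\le\lambda/2\,,\\
(\lambda+2)^2\le16D_j^2&\text{if }D_j>\lambda/2\,,\\
1+\nu&\text{if }D_j>3\lambda\,.
\end{cases}
\]
For $j\notin\cI$ we use $\rho_j\le2\nu+16D_j^2$. For $j\in\cI$ we use $\rho_j\le1+2\nu+16D_j^2\,{\bf 1}(D_j\le3\lambda)$. Therefore
\begin{equation}\label{eq:risk0}
\risk_x^0(s)\le\frac{|\cI|/n+2\nu}{s}+\frac{16}n\|x-x^\circ\|^2
+\frac{16}n\sum_{j\in\cI}\Delta_j^2\,{\bf 1}(s\Delta_j^2\le9\lambda^2)\,.
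\end{equation}

For critical $s$ we use $\risk_x^0(s)\le1/s$. Each pair of points of $\cA$ makes an interval $(s_-,s_+]$ critical, with $s_+/s_-=((2\lambda+2)/\nu)^2$. For each pair, add to the right side of \eqref{eq:risk0} the function $\min(1/s,1/s_-)\,{\bf 1}(s\le s_+)$. Its integral over $(0,\infty)$ is $O(\log(1/\nu))$.

The resulting bound holds for all $s$ and is nonincreasing. So it also bounds $\risk_x$. The last term of \eqref{eq:risk0} has integral at most $144\lambda^2|\cI|/n$. The lemma follows, because $\lambda^2K^8/n\le\nu$ and $|\cI|/n+2\nu\le\delta-5\nu$.
\end{proof}

\begin{proof}[Proof (Lemma \ref{lem:limit})]
It suffices to show that $\limsup_n\risk^0_{x(n)}(s_n)\le\mmse(s)$ along any subsequence on which $s_n\to s'\in[s,\infty]$. If $s'=\infty$, this follows from $\risk^0_x(s_n)\le1/s_n$.

Otherwise let ${\bf Y}=\sqrt{s'}\,\bX+{\bf Z}$, so that $s'\mmse(s')=\E\{(Z_0-\E[Z_0|{\bf Y}])^2\}$. Fix $\varepsilon>0$. By martingale convergence and density in $L^2$, there are $\ell$ and a continuous compactly supported function $\varphi$ with
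\[
\E\big\{(Z_0+\varphi(Y_{-\ell},\dots,Y_\ell))^2\big\}<s'\mmse(s')+\varepsilon\,.
\]
In case $(ii)$ of Definition~\ref{def:adm} we take $\ell=0$. Multilinear interpolation on the grid $h^{-1}\integers^{2\ell+1}$ approximates $\varphi$ uniformly as $h\to\infty$. So we may take $\varphi$ to be a finite combination of tents. The associated denoiser belongs to $\cF$ for all large $n$.

At signal-to-noise ratio $u$, a position with signal window $\xi$ incurs the loss
\[
\E\big\{\big(Z_0+\varphi(\sqrt u\,\xi+(Z_{-\ell},\dots,Z_\ell))\big)^2\big\}\,.
\]
This is bounded and jointly continuous in $(u,\xi)$. Positions affected by padding or by word boundaries form a vanishing fraction and have bounded loss. Weak convergence therefore gives $\limsup_n\risk^0_{x(n)}(s_n)\le\mmse(s')+\varepsilon/s'$. Let $\varepsilon\to0$ and use $\mmse(s')\le\mmse(s)$.
\end{proof}

\section{Mutual information and proof of Theorem \ref{thm:converse}}\label{app:info}

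We recall two known facts, with short proofs. Let $x=(X_1,\dots,X_n)$ and $Z\sim\normal(0,I_n)$. First,
\begin{equation}\label{eq:rate}
\Info(s)=\lim_{n\to\infty}\frac1n\,I(x;\sqrt s\,x+Z)\,.
\end{equation}
Indeed, by \cite{GSV05} the mutual information equals $\frac12\int_0^s\E\|x-\E[x|\sqrt u\,x+Z]\|^2\,\de u$. The error in each coordinate is at least $\mmse(u)$. For all but $2\ell$ coordinates, it is at most the error of the best estimate from a window of radius $\ell$. The latter tends to $\mmse(u)$ as $\ell\to\infty$. Dominated convergence gives \eqref{eq:rate}.

Second, uniformly in the integer $b\ge1$,
\begin{equation}\label{eq:entropy}
\Info(b^2)=\lim_{n\to\infty}\frac1n\,H(\lfloor bx\rfloor)+O(1)\,.
\end{equation}
To see this, put $Y=bx+Z$ and write
\[
I(x;Y)=H(\lfloor bx\rfloor)-H(\lfloor bx\rfloor\,|\,Y)+I(x;Y\,|\,\lfloor bx\rfloor)\,.
\]
The last term lies in $[0,\frac n2\log2]$. The conditional entropy is $O(n)$, because the integer variables $\lfloor bX_j\rfloor-\lfloor Y_j\rfloor$ have bounded second moments. Equation \eqref{eq:entropy} identifies $\ld$ and $\ud$ with their usual definitions through quantized entropy.

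\begin{proof}[Proof (Theorem \ref{thm:converse})]
Fix $0<s<s'$ and use the scheme provided for $\sigma^2=1/s'$. Let $Y=\sqrt s\,x+Z$ and $Y'=\sqrt{s'}x+Z'$, with fresh independent Gaussian noises. We condition throughout on $A$ and on any other randomness of the scheme. The chain rule gives
\[
I(x;Y')\le I(x;Y)+I(x;y\,|\,Y)+I(x;Y'\,|\,Y,y)\,.
\]
Observe that $y-AY/\sqrt s=w-AZ/\sqrt s$ and $Y'-\sqrt{s'}\,\widetilde x=Z'+\sqrt{s'}(x-\widetilde x)$. The Gaussian law maximizes entropy for a given second moment, so
\[
I(x;y\,|\,Y)\le\frac m2\log\Big(1+\frac{Bns'}{ms}\Big)\,,\qquad
I(x;Y'\,|\,Y,y)\le\frac n2\log\Big(1+\frac{s'}n\,\E\|\widetilde x-x\|^2\Big)\,.
\]
Divide by $n$ and use \eqref{eq:rate}. This yields
\[
2\Info(s')-2\Info(s)\le\delta\log\frac{s'}{s}+\delta\log\Big(1+\frac B\delta\Big)+\log(1+C)\,.
\]
The last two terms do not depend on $s$ or $s'$. Hence $d^*\le\delta$.
\end{proof}

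\end{document}
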